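# Pluriclosed threefolds satisfying the ∂∂̄-lemma are Kähler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact complex threefold which satisfies the $\partial\bar\partial$-lemma and carries a pluriclosed metric is Kähler. This answers a question of Dinew and Popovici in dimension three, the first open dimension. More generally, the Aeppli class of a pluriclosed metric on a compact threefold contains a Kähler metric as soon as it contains a closed form. We deduce that a compact Hermitian-symplectic threefold is Kähler if and only if $h^{2,0}=h^{0,2}$. This proves the Streets–Tian conjecture for threefolds with $h^{0,2}=0$, with $c_1=0$ and $b_1=0$, or with $b_2=1$, and for deformation limits of Kähler threefolds.

## 1. Introduction

All manifolds are connected. A Hermitian metric $\omega$ is *pluriclosed* if $\partial\bar\partial\omega=0$. It is *Hermitian-symplectic* if it is the $(1,1)$-part of a closed real 2-form.

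The Streets–Tian conjecture [ST, Question 1.7] predicts that every compact Hermitian-symplectic manifold is Kähler. On a manifold satisfying the $\partial\bar\partial$-lemma the two metric conditions coincide. Dinew and Popovici single out the resulting problem.

**Question** [DiP, Question 1.6]. *Must a compact complex manifold that satisfies the $\partial\bar\partial$-lemma and carries a pluriclosed metric be Kähler?*

### Previous results

For surfaces the answer is yes, and the Streets–Tian conjecture holds [Bu, La, LZ, ST].

In higher dimensions, the conjecture has been proved for classes with substantial additional structure. These include:

- manifolds bimeromorphic to Kähler manifolds (Chiose [Ch1]);
- twistor spaces (Verbitsky [Ve]);
- Strominger Kähler-like manifolds (Yau–Zhao–Zheng [YZZ]);
- manifolds with parallel Bismut torsion (Guo–Zheng [GZ] in the non-balanced case, Chen–Zheng [CZ] in the balanced case);
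- compact quotients of homogeneous spaces with compact isotropy (Cao–Chen [CC], following Kwong [Kw]).

For general threefolds, the known results stop short of producing a Kähler metric.

- Papayanov [Pa] obtained the $\partial\bar\partial$-lemma for $(1,1)$-forms on Hermitian-symplectic threefolds.
- Dinew and Popovici [DiP] introduced a functional on an Aeppli class whose critical points, if any exist, are Kähler. They also found a necessary cohomological condition for the class to contain a Kähler metric.
- Under the hypotheses of the Question, Liu and Rao [LR, Lemma 3.17] showed that every smooth compact surface in the threefold is Kähler.

### New results

**Theorem A.** *Let $X$ be a compact complex threefold. Let $\beta$ be a smooth closed real $(1,1)$-form and $\alpha$ a smooth real 1-form such that $\omega=\beta+(d\alpha)^{1,1}$ is positive definite. Then $\beta+i\partial\bar\partial\varphi$ is a Kähler form for some smooth real function $\varphi$.*

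**Corollary B.** *A compact complex threefold is Kähler if and only if it satisfies the $\partial\bar\partial$-lemma and carries a pluriclosed metric.*

*Proof.* Necessity is classical. Conversely, let $\omega$ be pluriclosed. Then $\partial\omega$ is $d$-closed and $\partial$-exact, so $\partial\omega=\partial\bar\partial\lambda$ for a $(1,0)$-form $\lambda$. The real form $\beta=\omega-\bar\partial\lambda-\partial\bar\lambda$ is closed. Apply Theorem A with $\alpha=\lambda+\bar\lambda$. ∎

Thus the Streets–Tian conjecture holds for all $\partial\bar\partial$-threefolds. So does the Fino–Vezzoni conjecture [FV], which predicts that a compact manifold with a balanced metric and a pluriclosed metric is Kähler.

The next two results do not assume the $\partial\bar\partial$-lemma.

**Theorem C.** *Every compact Hermitian-symplectic threefold $X$ satisfies*
$$h^{2,0}\le h^{0,2},\qquad h^{1,1}_{BC}+2h^{2,0}\le b_2 .$$
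*In each inequality, equality holds if and only if $X$ is Kähler.*

**Corollary D.** *A compact Hermitian-symplectic threefold $X$ is Kähler in each of the following cases:*

1. *$H^2(X,\mathcal O_X)=0$;*
2. *$b_1(X)=0$ and $c_1(X)=0$ in $H^2(X,\mathbb R)$;*
3. *$b_2(X)=1$;*
4. *$X$ is the central fibre of a proper holomorphic submersion over a disc, and the fibres over some sequence $t_j\to0$ are Kähler, or merely satisfy the $\partial\bar\partial$-lemma.*

We do not prove the full Streets–Tian conjecture in dimension three. Theorem C reduces it to the equality $h^{2,0}=h^{0,2}$. Nor do we answer the Question in dimension four or higher.

### Method

We complete the metric to a closed form $\Gamma=\omega+\sigma+\bar\sigma$, with $\sigma$ of type $(2,0)$, and use the positivity of its powers. In dimension three,
$$(\Gamma^2)^{2,2}=\omega^2+2\sigma\wedge\bar\sigma\ \ge\ \omega^2,\qquad \Gamma^3=\omega^3+6\,\omega\wedge\sigma\wedge\bar\sigma\ \ge\ \omega^3. \tag{1}$$
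In Lemma 1 and Theorem 1 of [YZZ] the same positivity is combined with parallel torsion to show that compact non-Kähler Strominger Kähler-like manifolds violate the $\partial\bar\partial$-lemma.

We combine it instead with a Hodge index inequality valid for every pluriclosed metric on a threefold. That inequality keeps the Gauduchon degree of $\beta$ from changing sign along the path $\omega+t\beta$. A positive degree prevents Monge–Ampère volumes from collapsing, so the path can be continued to $t=\infty$. To exclude a negative degree, we run the path backwards and contradict (1).

The scheme is modelled on the work of Buchdahl [Bu] and Lamari [La] on surfaces.

## 2. Notation and quoted results

Put $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. Forms are smooth, and a *metric* is a positive definite real $(1,1)$-form. For a real $(1,1)$-form $\theta$, not necessarily closed, let
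$$P(\theta)=\{\theta+dd^c\varphi:\ \varphi\in C^\infty(X,\mathbb R),\ \theta+dd^c\varphi>0\}.$$

A *Gauduchon form* on an $n$-fold is a positive definite $dd^c$-closed $(n-1,n-1)$-form. Integrals over subvarieties are computed on resolutions, so Stokes' theorem applies to them. The $(p,p)$-part of a closed $2p$-form is always $dd^c$-closed.

Let $(Y,\eta)$ be a compact Hermitian $n$-fold. We use the following results.

**(F1)** (Gauduchon [Ga].) For every metric $\gamma$ there is a unique Gauduchon form $G_\gamma=e^h\gamma^{n-1}$ with $\int\gamma\wedge G_\gamma=1$. It depends continuously on $\gamma$ in the smooth topology. If $G$ is a Gauduchon form and $F$ is a real top-degree form with $\int F=0$, then $dd^cu\wedge G=F$ has a smooth solution.

**(F2)** (Tosatti–Weinkove [TW, Corollary 1].) For every metric $\gamma$ and smooth positive volume form $\mu$, there are $\gamma'\in P(\gamma)$ and a constant $\kappa>0$ with $\gamma'^n=\kappa\mu$.

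Call a real $(1,1)$-form $\theta$ *big* if there are $\varepsilon>0$, a proper analytic subset $E\subset Y$, and a smooth function $\psi$ on $Y\setminus E$, bounded above, such that $\theta+dd^c\psi\ge\varepsilon\eta$ on $Y\setminus E$.

**(F3)** If there is $c>0$ with $\int\theta\wedge G\ge c\int\eta\wedge G$ for all Gauduchon forms $G$, then $\theta$ is big.

Indeed, Lamari's lemma [La, Lemme 3.3] gives a distribution $\psi$ with $dd^c\psi\ge c\eta-\theta$. Demailly's regularization [De] replaces it by a function with analytic singularities, with an arbitrarily small loss of positivity. Neither result requires $\theta$ to be closed.

**(F4)** ([DP, Lemma 2.1].) For every proper analytic subset $Z\subset Y$ there is a smooth function $\rho_Z$ on $Y\setminus Z$ that tends to $-\infty$ along $Z$ and satisfies $dd^c\rho_Z\ge-C\eta$.

**(F5)** (Angella–Guedj–Lu [AGL, Theorem B].) If $\omega$ is a pluriclosed metric on a compact threefold, then
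$$v(\omega):=\inf_{\gamma\in P(\omega)}\int\gamma^3>0 .$$

We also use the standard fact that, for fixed $C$, the functions with $\sup\varphi=0$ and $dd^c\varphi\ge-C\eta$ form a bounded subset of $L^1$.

From now on, $X$ is a compact complex threefold admitting a pluriclosed metric.

## 3. A positivity criterion for pluriclosed forms

Call a real $dd^c$-closed $(1,1)$-form $\theta$ on $X$ *positive on subvarieties* if, for some pluriclosed metric $\omega$,
$$\int_C\theta>0,\qquad \int_S\theta^2>0,\qquad\int_S\theta\wedge\omega>0$$
for all irreducible curves $C\subset X$ and all irreducible surfaces $S\subset X$.

The first lemma goes back to [Bu, La].

**Lemma 1.** *Let $\theta$ be a real $dd^c$-closed $(1,1)$-form on a smooth compact complex surface. Suppose that $\int\theta^2>0$, and that $\int\theta\wedge\eta>0$ for some Gauduchon form $\eta$. Then $\theta$ is big.*

*Proof.* For small $c>0$, the form $\theta'=\theta-c\eta$ satisfies the same hypotheses.

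Suppose $\int\theta'\wedge G=0$ for a Gauduchon form $G$. By (F1) there is $u$ with $(\theta'+dd^cu)\wedge G=0$. A trace-free real $(1,1)$-form on a surface has nonpositive square. Hence $\int\theta'^2=\int(\theta'+dd^cu)^2\le0$, a contradiction.

The Gauduchon forms are a convex set, so $\int\theta'\wedge G>0$ for all of them. Apply (F3). ∎

The next lemma adapts the gluing argument of Demailly and Păun [DP, Proposition 3.3] to forms that are not closed.

**Lemma 2.** *Let $\theta$ be positive on subvarieties.*

*(a) For every proper analytic subset $Z\subset X$, there is $\varphi\in C^\infty(X,\mathbb R)$ with $\theta+dd^c\varphi>0$ near $Z$.*

*(b) If $\theta$ is also big, then $P(\theta)\neq\emptyset$.*

*Proof.* We use induction on $p=\dim Z$, treating (b) as the case $Z=X$. If $Z$ is finite, use large multiples of $|z|^2$ in local coordinates, cut off away from $Z$.

Let $p\ge1$. Let $\pi_k:Y_k\to Z_k$ be resolutions of the $p$-dimensional irreducible components of $Z$, taking the identity if $Z=X$. Each $\pi_k^*\theta$ is big:

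- For $p=1$, it has positive integral.
- For $p=2$, apply Lemma 1 with $\eta$ equal to $\pi_k^*\omega$ plus a small multiple of a Gauduchon form on $Y_k$.
- For $p=3$, this is the hypothesis.

Let $\psi_k$ and $E_k$ be the corresponding functions and analytic sets.

Choose a nonempty analytic set $Z'\subset Z$ of dimension less than $p$. We require it to contain the singular locus of $Z$, the components of smaller dimension, the sets $\pi_k(E_k)$, and the loci over which the $\pi_k$ are not isomorphisms. On the manifold $Z\setminus Z'$, define
$$\psi=\psi_k\circ\pi_k^{-1}+\delta\rho_{Z'}\quad\text{on } Z_k\setminus Z'.$$
For small $\delta>0$ we have $\theta|_{Z\setminus Z'}+dd^c\psi>0$, and $\psi\to-\infty$ along $Z'$.

By induction, there are $\varphi'\in C^\infty(X,\mathbb R)$ and an open set $U\supset Z'$ with $\theta+dd^c\varphi'>0$ near $\overline U$. Subtract a constant so that $\varphi'<\psi-2$ on the compact set $Z\cap\partial U$.

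Let $\widetilde\max$ be a regularized maximum which equals the maximum when its arguments differ by at least 1. Define $f$ on $Z\setminus Z'$ by
$$f=\widetilde\max(\psi,\varphi')\ \text{ in } U,\qquad f=\psi\ \text{ outside } U.$$
Then $f$ is smooth, and $f=\varphi'$ near $Z'$. Moreover $\theta|_{Z\setminus Z'}+dd^cf>0$, because $\widetilde\max$ is convex and its partial derivatives are nonnegative with sum 1.

The function $f-\varphi'$ has compact support in $Z\setminus Z'$, which is a closed submanifold of $X\setminus Z'$. Hence $f$ extends to $F\in C^\infty(X,\mathbb R)$ with $F=\varphi'$ on an open neighbourhood $V\subset U$ of $Z'$. If $Z=X$, we are done.

Otherwise put $r=\sum_a\chi_a\sum_l|g_{a,l}|^2$. Here $(\chi_a)$ is a finite partition of unity, and the $g_{a,l}$ generate the ideal of $Z$ near the support of $\chi_a$. At points of $Z$,
$$dd^cr=\sum_{a,l}\chi_a\, i\,dg_{a,l}\wedge d\bar g_{a,l}\ge0 .$$
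At smooth points of $Z$, the kernel of this form is exactly the tangent space of $Z$.

The set $Z\setminus V$ is compact and consists of smooth points. So for large $M$, the form $\theta+dd^c(F+Mr)$ is positive definite at every point of $Z$, and hence near $Z$. ∎

The third lemma uses the Monge–Ampère argument of Chiose [Ch2] and Popovici [Po].

**Lemma 3.** *Let $\theta_j\to\theta$ be a smoothly convergent sequence of real $(1,1)$-forms on $X$ with $P(\theta_j)\ne\emptyset$. Suppose there is $\delta>0$ with $\int\gamma^3\ge\delta$ for all $j$ and all $\gamma\in P(\theta_j)$. Then $\theta$ is big.*

*Proof.* Fix a pluriclosed metric $\omega$. Let $\gamma=\theta_j+dd^c\varphi>0$ with $\sup\varphi=0$. Since $\int(dd^c\varphi)^2\wedge\omega=0$, the $L^1$ bound on $\varphi$ gives
$$\int\gamma^2\wedge\omega=\int\theta_j^2\wedge\omega+2\int\varphi\,dd^c(\theta_j\wedge\omega)\le C,$$
with $C$ independent of $j$ and $\gamma$.

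Let $G$ be a Gauduchon form with $\int\omega\wedge G=1$. By (F2), choose $\gamma\in P(\theta_j)$ with $\gamma^3=\kappa\,\omega\wedge G$. Then $\kappa=\int\gamma^3\ge\delta$.

Put $s=\operatorname{tr}_\gamma\omega=3\gamma^2\wedge\omega/\gamma^3$, so that $\omega\le s\gamma$. By Cauchy–Schwarz,
$$1\le\Big(\int s^{-1}\omega\wedge G\Big)\Big(\int s\,\omega\wedge G\Big)\le\Big(\int\gamma\wedge G\Big)\,\frac3\kappa\int\gamma^2\wedge\omega\le\frac{3C}{\delta}\int\theta_j\wedge G .$$
Letting $j\to\infty$ gives $\int\theta\wedge G\ge\delta/(3C)$. Apply (F3). ∎

## 4. Moving a pluriclosed metric in a closed direction

Let $N=H^{1,1}_{BC}(X,\mathbb R)$ be the finite-dimensional space of closed real $(1,1)$-forms modulo $dd^c$-exact forms. For a pluriclosed metric $\gamma$ and closed real $(1,1)$-forms $a,b$, put
$$q_\gamma(a,b)=\int a\wedge b\wedge\gamma,\qquad\deg_\gamma a=\int a\wedge G_\gamma .$$
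Both depend only on the classes of $a$ and $b$ in $N$, because $dd^c\gamma=0$ and $dd^cG_\gamma=0$.

**Lemma 4 (Hodge index).** *The form $q_\gamma$ is negative definite on $\ker(\deg_\gamma)\subset N$.*

*Proof.* By (F1), a class of degree zero has a representative $a$ with $a\wedge\gamma^2=0$. Its eigenvalues $\lambda_i$ with respect to $\gamma$ sum to zero. Therefore
$$a^2\wedge\gamma=\tfrac13\sum_{i<j}\lambda_i\lambda_j\,\gamma^3=-\tfrac16\sum_i\lambda_i^2\,\gamma^3 .$$
The integral is negative unless $a=0$. ∎

**Lemma 5 (nonnegative degree prevents collapse).** *Let $\omega$ be a pluriclosed metric and $b$ a closed real $(1,1)$-form. If $\gamma\in P(\omega+b)$ and $\deg_\gamma b\ge0$, then $\int\gamma^3\ge v(\omega)$.*

*Proof.* By (F2), choose $\omega'\in P(\omega)$ with $\omega'^3=\kappa\gamma^3$. The arithmetic–geometric mean inequality gives $\omega'\wedge G_\gamma\ge\kappa^{1/3}\gamma\wedge G_\gamma$. Integrating,
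$$\kappa^{1/3}\le\int\omega\wedge G_\gamma=1-\deg_\gamma b\le1 .$$
Thus $\int\gamma^3\ge\int\omega'^3\ge v(\omega)$. ∎

**Proposition 6.** *Let $\omega$ be a pluriclosed metric, let $b$ be a closed real $(1,1)$-form with $\deg_\omega b>0$, and let $0<T\le\infty$. Suppose that for every $t\in[0,T)$:*

*(i) $\omega+tb$ is positive on subvarieties;*

*(ii) $\int b^2\wedge(\omega+tb)\ge0$.*

*Then for every $t\in[0,T)$ the set $P(\omega+tb)$ is nonempty, and each of its members $\gamma$ satisfies $\int\gamma^3\ge v(\omega)$.*

*Proof.* The set $\mathcal P=\bigcup_{0\le t<T}P(\omega+tb)$ is convex and consists of pluriclosed metrics. The class of $b$ in $N$ is nonzero, since $\deg_\omega b>0$.

By (ii), $q_\gamma(b,b)\ge0$ for all $\gamma\in\mathcal P$. Lemma 4 then shows that $\deg_\gamma b$ never vanishes on $\mathcal P$. By continuity it is positive throughout $\mathcal P$. Lemma 5, applied to $tb$, gives the volume bound.

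The set $I=\{t\in[0,T):P(\omega+tb)\ne\emptyset\}$ is open in $[0,T)$ and contains $0$. Suppose $t_j\in I$ and $t_j\to t<T$. By the volume bound, (F5) and Lemma 3, the form $\omega+tb$ is big. By (i) and Lemma 2(b), $t\in I$. Hence $I=[0,T)$. ∎

## 5. Proof of Theorem A

Let $\omega=\beta+(d\alpha)^{1,1}>0$. This metric is pluriclosed. Put
$$\Gamma=\beta+d\alpha=\omega+\sigma+\bar\sigma,\qquad\sigma=(d\alpha)^{2,0}.$$
Stokes' theorem, comparison of types, and (1) give
$$A:=\int\beta^3=\int\beta^2\wedge\omega=\int\Gamma^3>0. \tag{2}$$
In the same way, for irreducible curves $C$ and surfaces $S$,
$$\int_C\beta=\int_C\omega>0,\qquad\int_S\beta^2=\int_S\beta\wedge\omega=\int_S\Gamma^2>0. \tag{3}$$
In particular, $\beta$ is positive on subvarieties.

By (2) and Lemma 4, $\deg_\omega\beta\ne0$. We first show that this degree can be taken positive. We may change $\beta$ by a $dd^c$-exact form, and change $\alpha$ in any way that keeps $\omega$ positive. Such changes affect neither the conclusion of the theorem nor the validity of (2) and (3).

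### Step 1. Making the metric Kähler near an analytic set

**Lemma 7.** *Given a proper analytic subset $Z\subset X$, we can choose $\beta$ and $\alpha$ so that $\sigma=0$ near $Z$.*

*Proof.* We may assume $Z\ne\emptyset$. By Lemma 2(a), after replacing $(\beta,\alpha)$ by $(\beta+dd^c\varphi,\alpha-d^c\varphi)$, we have $\beta\ge c\,\omega$ on an open set $U\supset Z$, with $0<c\le\frac12$.

Let $\psi$ be a small positive multiple of $\rho_Z$, so that $\omega+dd^c\psi\ge\omega/2$ on $X\setminus Z$. Choose $M$ with $\psi>-M$ on $X\setminus U$.

Given $\varepsilon>0$, take a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=0$ near $-\infty$, $\chi=1$ on $[-M,\infty)$, and $0\le\chi'\le\varepsilon$. Put
$$\alpha'=\chi(\psi)\,(\alpha+d^c\psi).$$
This form vanishes near $Z$, so it extends smoothly to $X$. On $X\setminus Z$,
$$\beta+(d\alpha')^{1,1}=(1-\chi(\psi))\beta+\chi(\psi)(\omega+dd^c\psi)+\chi'(\psi)\big(d\psi\wedge(d^c\psi+\alpha)\big)^{1,1}.$$

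Write $\alpha=i(\bar\lambda-\lambda)$ with $\lambda$ of type $(1,0)$. Then
$$\big(d\psi\wedge(d^c\psi+\alpha)\big)^{1,1}=i(\partial\psi+\lambda)\wedge\overline{(\partial\psi+\lambda)}-i\lambda\wedge\bar\lambda\ \ge\ -C\omega,$$
with $C$ independent of $\varepsilon$.

Thus $\beta+(d\alpha')^{1,1}$ is at least $(c-C\varepsilon)\omega$ on $U$, and at least $\omega/2$ outside $U$. Choose $\varepsilon$ small and replace $\alpha$ by $\alpha'$. ∎

### Step 2. The sign of the degree

**Lemma 8.** *We can choose $\beta$ and $\alpha$ so that $\deg_\omega\beta>0$.*

*Proof.* For an irreducible surface $S\subset X$, let $\{S\}\in N$ be the first Bott–Chern class of $\mathcal O_X(S)$. By the Poincaré–Lelong formula, $\int_X\{S\}\wedge\Phi=\int_S\Phi$ for every $dd^c$-closed $(2,2)$-form $\Phi$. In particular, $\deg_\omega\{S\}>0$.

*Case 1: $X$ contains infinitely many irreducible surfaces.* Their classes satisfy a nontrivial linear relation in $N$. Since all their degrees are positive, the relation has the form
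$$b:=\sum_i a_i\{S_i\}=\sum_j a'_j\{S'_j\},$$
where both sums are nonempty, all coefficients are positive, and $S_i\ne S'_j$ for all $i,j$.

On a resolution of $S_i$, the divisor $S'_j$ pulls back to an effective divisor, possibly zero. The number $q_\omega(\{S_i\},\{S'_j\})$ is the integral of the pullback of $\omega$ over this divisor. Hence $q_\omega(b,b)\ge0$. By (3), we also have $q_\omega(\beta,b)>0$.

Put $x=\deg_\omega\beta/\deg_\omega b$. Lemma 4, applied to $\beta-xb$, gives
$$2x\,q_\omega(\beta,b)\ge q_\omega(\beta,\beta)+x^2q_\omega(b,b)\ge A>0 .$$
So $x>0$, and $\deg_\omega\beta>0$.

*Case 2: $X$ contains finitely many irreducible surfaces, possibly none.* By Lemma 7 we may assume that $\sigma=0$ near their union.

Suppose that $\deg_\omega\beta<0$. We check the hypotheses of Proposition 6 with $b=-\beta$ and $T=1$.

Near each surface $S$ we have $\omega=\Gamma$. So for $0\le t<1$, (3) gives
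$$\int_S(\omega-t\beta)^2=(1-t)^2\int_S\omega^2>0,\qquad\int_S(\omega-t\beta)\wedge\omega=(1-t)\int_S\omega^2>0 .$$
Also, by (2) and (3),
$$\int_C(\omega-t\beta)=(1-t)\int_C\omega>0,\qquad \int\beta^2\wedge(\omega-t\beta)=(1-t)A>0.$$

The proposition yields $\gamma_t\in P(\omega-t\beta)$ with $\int\gamma_t^3\ge v(\omega)$ for all $t\in[0,1)$. The form $\gamma_t+\sigma+\bar\sigma$ is closed and cohomologous to $(1-t)\beta$. By (1),
$$0<v(\omega)\le\int\gamma_t^3\le(1-t)^3A .$$
This is impossible for $t$ close to 1. Since the degree is nonzero, it is positive. ∎

### Step 3. The Kähler metric

Assume now that $\deg_\omega\beta>0$. By (2) and (3), Proposition 6 applies with $b=\beta$ and $T=\infty$. After rescaling, we obtain
$$P(\theta_j)\ne\emptyset,\qquad\theta_j=\beta+\omega/j,\quad j=1,2,\dots$$

Let $\gamma=\theta_j+dd^c\varphi>0$ with $\sup\varphi=0$. We have $dd^c\theta_j=0$ and $dd^c(\theta_j^2)=j^{-2}dd^c(\omega^2)$. Therefore
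$$\int\gamma^3=\int\theta_j^3+\frac3{j^2}\int\varphi\,dd^c(\omega^2).$$
These functions $\varphi$ are bounded in $L^1$, uniformly in $j$. Hence $\int\gamma^3\ge A/2$ for all large $j$ and all $\gamma\in P(\theta_j)$.

By Lemma 3, $\beta$ is big. By (3) and Lemma 2(b), $P(\beta)\neq\emptyset$. Every member of $P(\beta)$ is a Kähler form. This proves Theorem A. ∎

**Remark.** The $E_2$-torsion class of [DiP] is the class in $E_2^{0,2}(X)\subset H^{0,2}(X)$ of the $(0,2)$-part $\bar\sigma$ of a particular closed completion $\Gamma$ of $\omega$. Dinew and Popovici prove that it must vanish if the Aeppli class of $\omega$ contains a Kähler metric. Theorem A gives the converse. Indeed, if $\bar\sigma=\bar\partial\xi$, then $\beta=\Gamma-d(\xi+\bar\xi)$ is a closed real $(1,1)$-form in that Aeppli class.

## 6. Hermitian-symplectic threefolds

Let $\Gamma=\omega+\sigma+\bar\sigma$ be any closed real 2-form on $X$ with $\omega>0$. By (1),
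$$G_1=(\Gamma^2)^{2,2}=\omega^2+2\sigma\wedge\bar\sigma$$
is a Gauduchon form. It is the form constructed in [YZZ, Lemma 1].

Every holomorphic 2-form $\tau$ on $X$ is closed, since $d\tau$ has type $(3,0)$ and $\int d\tau\wedge d\bar\tau=0$.

**Lemma 9.** *Let $b$ be a closed real $(1,1)$-form and $\tau$ a holomorphic 2-form. If $b+\tau+\bar\tau$ is $d$-exact, then $\tau=0$ and $b$ is $dd^c$-exact.*

The case $\tau=0$ is the result of [Pa] mentioned in the introduction. Our proof does not use it.

*Proof.* Put $R=\tau+\bar\tau$, so that $b$ is cohomologous to $-R$. Then
$$q_\omega(b,b)=\int b^2\wedge\Gamma=\int R^2\wedge\Gamma=2\int\tau\wedge\bar\tau\wedge\omega\ge0 .$$
If $b$ is $dd^c$-exact, this forces $\tau=0$, and we are done.

Suppose that $b$ is not $dd^c$-exact. By Lemma 4, $\deg_\omega b\ne0$. Changing the signs of both $b$ and $\tau$ if necessary, we may assume $\deg_\omega b>0$.

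Comparison of types gives
$$\int b^3=-\int b^2\wedge R=0,\qquad\int_Cb=-\int_CR=0,\qquad\int_Sb^2=-\int_Sb\wedge R=0 .$$
The last identity implies $2\int_S\tau\wedge\bar\tau=\int_Sb^2=0$. Thus $\tau$ restricts to zero on the regular part of $S$, and
$$\int_Sb\wedge\omega=\int_Sb\wedge\Gamma=-\int_SR\wedge\Gamma=0 .$$
Proposition 6 therefore applies with $T=\infty$. It gives metrics $\gamma_t\in P(\omega+tb)$ for all $t\ge0$.

Define a norm on $(2,0)$-forms by $\|\rho\|_t^2=\int\gamma_t\wedge\rho\wedge\bar\rho$. We make three estimates as $t\to\infty$.

- The form $\gamma_t+(\sigma+t\tau)+\overline{(\sigma+t\tau)}$ is closed and cohomologous to $\Gamma$. By (1), $6\|\sigma+t\tau\|_t^2\le\int\Gamma^3$.
- We have $2\|\sigma\|_t^2\le\int\gamma_t\wedge G_1=\int(\omega+tb)\wedge G_1=O(t)$.
- The form $\tau\wedge\bar\tau$ is closed, and $\int b\wedge\tau\wedge\bar\tau=-\int R\wedge\tau\wedge\bar\tau=0$. So $\|\tau\|_t^2=\int\omega\wedge\tau\wedge\bar\tau$ is independent of $t$.

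The triangle inequality gives $t\|\tau\|_t=O(\sqrt t)$. Hence $\tau=0$.

Now $b$ is $d$-exact, so $\int b\wedge G_1=\int b\wedge\Gamma^2=0$. Choose a constant $C$ with $G_\omega\le CG_1$. Then for all $t\ge0$,
$$1+t\deg_\omega b=\int\gamma_t\wedge G_\omega\le C\int\gamma_t\wedge G_1=C\int\omega\wedge G_1 .$$
This contradicts $\deg_\omega b>0$. ∎

**Proof of Theorem C.** By Lemma 9, the real-linear map
$$N\oplus H^0(X,\Omega^2_X)\to H^2(X,\mathbb R),\qquad(b,\tau)\mapsto[b+\tau+\bar\tau], \tag{4}$$
is injective. This proves the second inequality.

The conjugate-linear map
$$H^0(X,\Omega^2_X)\to H^{0,2}(X),\qquad\tau\mapsto[\bar\tau], \tag{5}$$
is also injective. Indeed, if $\bar\tau=\bar\partial\xi$, then $b=d(\xi+\bar\xi)-\tau-\bar\tau$ is a closed real $(1,1)$-form, and Lemma 9 gives $\tau=0$. This proves the first inequality.

If either inequality is an equality, then $[\Gamma]$ lies in the image of (4). For the second inequality this is immediate. For the first, (5) is onto and $\bar\partial\bar\sigma=0$, so $\bar\sigma=\bar\tau+\bar\partial\xi$ with $\tau$ holomorphic. Then $\Gamma-\tau-\bar\tau-d(\xi+\bar\xi)$ is a closed real $(1,1)$-form.

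In both cases $\Gamma=\beta+\tau+\bar\tau+d\alpha$, with $\beta$ a closed real $(1,1)$-form and $\alpha$ real. Taking $(1,1)$-parts gives $\omega=\beta+(d\alpha)^{1,1}$. By Theorem A, $X$ is Kähler.

Conversely, both equalities hold on a Kähler manifold by Hodge theory. ∎

**Proof of Corollary D.**

(1) If $h^{0,2}=0$, the first inequality of Theorem C is an equality.

For (2) and (3), we first note that every class in $H^{0,1}(X)$ has a $d$-closed representative. If $\bar\partial\xi=0$, then $d\xi=\partial\xi$ is an exact $(1,1)$-form. Lemma 9, applied to its real and imaginary parts, gives $\partial\xi=\partial\bar\partial f$. So $\xi-\bar\partial f$ is closed.

We also note that $c_1(X)=0$ and $h^{0,1}=0$ together imply $h^{0,2}=0$. The zero divisor $D$ of a nonzero section of $K_X$ satisfies $\int_D\Gamma^2=0$, so it is empty by the first inequality in formula (1). Hence $h^{0,3}=h^0(K_X)\le1$. The Riemann–Roch theorem gives
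$$1+h^{0,2}-h^{0,3}=\chi(\mathcal O_X)=\tfrac1{24}c_1c_2=0,$$
and therefore $h^{0,2}=0$.

(2) If $b_1=0$, every closed $(0,1)$-form is $d$-exact, hence $\bar\partial$-exact. So $h^{0,1}=0$. Then $h^{0,2}=0$, and case (1) applies.

(3) If $N\ne0$, the second inequality of Theorem C is an equality. If $N=0$, then $c_1(X)=0$, since $c_1$ is represented by a closed real $(1,1)$-form. Moreover, for a closed $(0,1)$-form $\xi$, the closed semipositive form $i\bar\xi\wedge\xi$ has degree zero, so $\xi=0$. Thus $h^{0,1}=0$, and again case (1) applies.

(4) The fibres over the points $t_j$ satisfy $h^{1,1}_{BC}+2h^{2,0}=b_2$. Bott–Chern and Dolbeault numbers are upper semicontinuous in such families [KS, Sc], and $b_2$ is constant. Hence $h^{1,1}_{BC}(X)+2h^{2,0}(X)\ge b_2(X)$. By Theorem C, equality holds and $X$ is Kähler. ∎
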